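\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.2cm]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\cS}{\mathcal{S}}

\begin{document}

\title{Loss of uniqueness for the Stochastic Wave equation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that the one-dimensional Stochastic Wave (SW) equation with space-time white noise is pathwise unique for all noise coefficients with a given concave modulus of continuity $\omega$ if and only if $\int_0 dr/\omega(r)=\infty$. Hence the critical H\"older exponent, which is $1/2$ for scalar It\^o equations and $3/4$ for the stochastic heat equation, equals $1$ for SW. This answers a question of Gomez, Lee, Mueller, Neuman and Salins. Uniqueness can be lost for all smooth initial data even when the coefficient is bounded away from zero, and in our examples of this kind no solution is determined by the noise in its backward light cones.
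\end{abstract}

\section{The Stochastic Wave (SW) equation}

The SW equation, studied in \cite{Wa,CN}, describes a string driven by a random force whose strength depends on the displacement $u(t,x)$. It reads
\begin{equation}
u_{tt}-u_{xx}=\sigma(u)\dot W,\qquad u(0,\cdot)=u_0,\quad u_t(0,\cdot)=u_1, \label{SW}
\end{equation}
where $W$ is white noise on the strip $[0,T]\times\mathbb R$. Throughout, $T>0$ is arbitrary and the data $u_0\in C^1(\mathbb R)$, $u_1\in C(\mathbb R)$ are deterministic. Let $w\in C^1$ be the free wave with these data, and let $\Delta(z)=\{(s,y):0\le s\le t,\ |y-x|\le t-s\}$ be the backward cone of $z=(t,x)$. A \emph{solution} is a continuous adapted field $u$, on a filtered probability space carrying a white noise $W$ for that filtration, such that
\begin{equation}
u(z)=w(z)+\frac12\int_{\Delta(z)}\sigma(u)\,dW . \label{mild}
\end{equation}
\emph{Pathwise uniqueness} means that two solutions with the same data, filtration and noise coincide. We call a field \emph{causal} if its value at each $z$ is measurable for the completed $\sigma$-field of the noise in $\Delta(z)$. Causal solutions are the strong solutions that respect the speed of propagation. For Lipschitz $\sigma$, Picard iteration gives a unique solution, and it is causal.

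A \emph{modulus} is a continuous, concave, nondecreasing function $\omega$ on $[0,\infty)$ with $\omega(0)=0$ and $\omega(r)>0$ for $r>0$. We say that $\sigma$ \emph{has modulus} $\omega$ if $|\sigma(y)-\sigma(y')|\le\omega(|y-y'|)$. Concavity gives
\begin{equation}
\min(1,k)\,\omega(r)\le\omega(kr)\le\max(1,k)\,\omega(r),\qquad k,r\ge0. \label{scale}
\end{equation}
Consequently, for a random variable $V$ with $L^2$ norm $\|V\|_2$,
\begin{equation}
E\,\omega(|V|)^2\le 2\,\omega(\|V\|_2)^2. \label{jensen}
\end{equation}

\begin{remark}[The uniqueness problem]
For $dX=\sigma(X)\,dB$, pathwise uniqueness holds at H\"older exponent $1/2$ \cite{YW}. It can fail at every smaller exponent, even if $\sigma$ is bounded away from zero \cite{Ba}. For the heat equation with white noise it holds above $3/4$ \cite{MP} and at $3/4$ \cite{LXY}, and it can fail below $3/4$ \cite{MMP}.

Gomez, Lee, Mueller, Neuman and Salins \cite{GLMNS} raised the problem of finding the critical exponent for \eqref{SW}. Theirs is the closest earlier work. By a time change, they proved non-uniqueness from zero data for the model equation $\ddot X=|X|^\alpha\dot B$ with $0<\alpha<1$. For SW on an interval, Han \cite{Han} proved uniqueness \emph{in law} for nondegenerate coefficients with exponent above $3/4$. See \cite{HT} for recent work on non-Lipschitz coefficients in three dimensions. We know of no earlier example of non-uniqueness for \eqref{SW} with a H\"older coefficient. Theorem \ref{main} below decides the question for every modulus.
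\end{remark}

Solutions for rough $\sigma$ are obtained by a standard compactness argument. The alternative in the next lemma is that of Gy\"ongy and Krylov \cite{GK}. Fields are given the topology of locally uniform convergence, and $W$ is identified with its Brownian sheet.

\begin{lemma}[Approximation of SW]\label{approx}
Let $\sigma$ have a modulus, let the Lipschitz functions $\sigma_n$ converge uniformly to $\sigma$, and let $u^n$ solve \eqref{mild} with coefficient $\sigma_n$. The laws of $(u^n,u^m,W)$ are tight, and every limit point as $n,m\to\infty$ consists of two solutions with the same noise. Either $u^n$ converges in probability to a causal solution, or pathwise uniqueness fails. The same holds if the integral in \eqref{mild} is restricted to a fixed forward cone.
\end{lemma}

\begin{proof}
The $\sigma_n$ have uniformly linear growth. The Burkholder and Gronwall inequalities therefore bound all moments of $u^n$ on compact sets, uniformly in $n$, and give
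\[
\|(u^n-w)(z)-(u^n-w)(z')\|_p\le C_p|z-z'|^{1/2}
\]
there. Kolmogorov's criterion yields tightness. By \eqref{jensen}, the fields $\sigma(u^n)$ are locally equicontinuous in $L^2$, so their stochastic integrals are approximated in $L^2$ by Riemann sums, uniformly in $n$. These sums pass to the limit in law. So does the independence of the future noise from the past of the triple. Thus each limit point is a pair of solutions, for the filtration generated by the limiting triple.

If $u^n$ is Cauchy in probability, its limit is a solution and inherits causality. Otherwise, for a bounded metric, $E\operatorname{dist}(u^{n_k},u^{m_k})$ stays away from zero along some $n_k,m_k\to\infty$. A limit point of this sequence consists of two different solutions.
\end{proof}

Mollification always supplies such a sequence $\sigma_n$.

\subsection{Osgood Lemma: the mechanism for uniqueness}

The sufficient condition is elementary. It uses the fact that SW is of second order in time.

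\begin{lemma}[Osgood Lemma]\label{osgood}
If $\sigma$ has modulus $\omega$ and $\int_0^1dr/\omega(r)=\infty$, then pathwise uniqueness holds and there is a causal solution.
\end{lemma}

\begin{proof}
Let $u,u'$ be two solutions and fix a backward cone $\Delta$. Let $\tau$ be the first time at which $|u|+|u'|\ge n$ somewhere in $\Delta$, and put
\[
\phi(t)=\sup\big\{E[(u-u')^2(s,x)1_{s<\tau}]:(s,x)\in\Delta,\ s\le t\big\}\le n^2 .
\]
The It\^o isometry and \eqref{jensen} give
\[
\phi(t)\le F(t):=\int_0^t(t-s)\,\omega\big(\sqrt{\phi(s)}\big)^2ds .
\]
Thus $F(0)=F'(0)=0$ and $0\le F''\le\omega(\sqrt F)^2$ almost everywhere. Multiplying by $F'$ and integrating gives $(F')^2\le2F\,\omega(\sqrt F)^2$. Hence $(\sqrt F)'\le\omega(\sqrt F)$ wherever $F>0$, and the divergence of the integral forces $F\equiv0$. Let $n\to\infty$ to obtain uniqueness. Existence follows from Lemma \ref{approx}.
\end{proof}

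\begin{remark}[Method for the converse]
Large moments of the difference of two solutions may be carried by rare events, so the converse needs pathwise information. Crisan and Holm \cite{CrH} met a similar gap between mean and pathwise behaviour in their study of wave breaking for the stochastic Camassa--Holm equation. They restrict the equation to a curve on which it becomes scalar, and write the stochastic integral as a Brownian motion run by a clock which also controls the drift. The noise then costs only the maximum of a Brownian motion with negative drift, and a deterministic inequality for the clock remains.

We follow this plan on the characteristics of SW. The deterministic statement about the clock is Lemma \ref{layer}. Their absorption of the noise by the drift is used in Lemma \ref{average}.
\end{remark}

\section{Characteristic form of the SW equation}

Put $a=t-x$ and $b=t+x$, so that $da\,db=2\,dt\,dx$. Fix a square $\cS$ in the strip whose sides are parallel to the $a$ and $b$ axes and have length $h\le1$. Let $z_0$ be its lowest vertex and $z_1$ its highest. We translate $(a,b)$ so that $\cS=[0,h]^2$, and write $|\cdot|$ for Lebesgue measure in these variables.

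Let $\mathbf W$ be a finite vector of independent white noises. Let $H$ be a vector field on $\cS$ which is causal for $\mathbf W$, and continuous both pathwise and in $L^2$. We study continuous fields of the form
\begin{equation}
Y(z)=\frac12\int_{\Delta(z)\cap\cS}H\cdot d\mathbf W,\qquad z\in\cS. \label{Y}
\end{equation}
The \emph{density} of $Y$ is $\rho=|H|^2/8$, and its \emph{clock} is
\begin{equation}
Q(a,b)=\int_0^a\!\!\int_0^b\rho\,db'\,da'. \label{Q}
\end{equation}
We set $\rho=Q=0$ when $a<0$ or $b<0$. Note that the derivative $Q_a=\int_0^b\rho\,db'$ is nondecreasing in $b$, and that $Q_b=\int_0^a\rho\,da'$ is nondecreasing in $a$.

\subsection{Brownian motions along the characteristics}

\begin{lemma}[Characteristic martingales, cf.\ \cite{CW}]\label{null}
For fixed $b$, the process $a\mapsto Y(a,b)$ is a martingale for the filtration generated by the noise in $\{a'\le a\}$. Its quadratic variation is $Q(a,b)$. The same holds with $a$ and $b$ exchanged. The corresponding statements hold with the cone $\Delta(z_1)$ in place of $\cS$.
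\end{lemma}

\begin{proof}
Take a fine grid in the $(a,b)$ variables, and discard any cells not contained in the region. On each cell $R$, replace $H$ by its value at the lowest vertex $z_R$. The integral becomes $\frac12\sum_RH(z_R)\cdot\mathbf W(R\cap\Delta(z))$. By causality, $H(z_R)$ depends only on noise which precedes $R$ in each of the variables $t$, $a$ and $b$. The assertions therefore hold for this sum. The step fields converge to $H$ in $L^2(dP\,da\,db)$, so the assertions pass to the limit.
\end{proof}

We use the following facts about a standard Brownian motion $B$. For the first three, see \cite{RY}.
\begin{enumerate}
\item[(B1)] On an enlarged probability space, a continuous martingale $M$ with $M_0=0$ can be written as $B(\langle M\rangle)$.
\item[(B2)] For $\kappa>0$, the variable $\sup_{s\ge0}(B(s)-\kappa s)$ is exponential with mean $1/(2\kappa)$.
\item[(B3)] The variable $B^*=\sup_{s\le1}|B(s)|$ has all moments. So does the supremum $l^*$, over all levels, of the local time at time $1$.
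\item[(B4)] Let $\nu$ count the successive displacements of size $\mu$ which $B$ completes by time $q\ge\mu^2$. Then $\|\nu\|_p\le C_p\,q/\mu^2$.
\end{enumerate}
For (B4), the durations of the displacements are $\mu^2T_j$, with $T_j$ positive, independent and identically distributed. Hence $P(\nu\ge n)\le e^{q/\mu^2}(Ee^{-T_1})^n$.

\subsection{Thin Layer Lemma: the mechanism for separation}

Suppose that $\rho$ is comparable to $g(|Y|)^2$ for a modulus $g$. If $Y^2$ could be replaced by its clock, we would have $Q_{ab}\approx\lambda^2Q$ near the level $Q=q$, where $\lambda=g(\sqrt q)/\sqrt q$. The clock would then double in a time of order $1/\lambda$. The following deterministic lemma reaches this conclusion, in measure, from information on single characteristics. The level is normalised to $q=1$, and $G_\varepsilon$ will later be the set where $\varepsilon\le|Y|\le1/\varepsilon$.

\begin{lemma}[Thin Layer Lemma]\label{layer}
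Let $c_0,\beta\in(0,1]$ and $\lambda\ge1$. Let $\rho\ge0$ be continuous on $\cS$, define $Q$ by \eqref{Q}, and let $G_\varepsilon\subset\cS$ be Borel sets. Suppose that $\xi:[0,h]\to[1,\infty]$ is measurable and that, whenever $Q(a,b)\le1$ and $\lambda^{-\beta}\le\varepsilon\le1$,
\begin{align}
\int_0^a(\rho\,Q_a)(a',b)\,da'&\le\lambda^2\xi(b), \label{A}\\
\int_0^a(1_{G_\varepsilon^c}\,Q_a)(a',b)\,da'&\le\varepsilon\,\xi(b), \label{B}\\
Q_b(a,b)&\ge c_0\lambda^2\varepsilon^2\int_0^a1_{G_\varepsilon}(a',b)\,da'-\lambda^{-5\beta}\xi(b). \label{C}
\end{align}
Suppose the same inequalities hold with $a$ and $b$ exchanged and with a function $\zeta(a)$ in place of $\xi(b)$. Then, with $N=20/\beta$,
\begin{equation}
\big|\{\tfrac12<Q\le1\}\big|\le\frac{C(c_0,\beta)}{\lambda}\int_0^h(\xi^N+\zeta^N). \label{thin}
\end{equation}
\end{lemma}

\begin{proof}
Extend $\xi$ and $\zeta$ by $1$ to the negative axis. Let $\xi^*(b)=\sup_{l>0}l^{-1}\int_{b-l}^b\xi\ge1$, and define $\zeta^*$ in the same way. For a large constant $C_1=C_1(c_0,\beta)\ge1$, put
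\[
s(b)=C_1\xi^*(b)^N/\lambda,\qquad s'(a)=C_1\zeta^*(a)^N/\lambda .
\]
We first prove that
\begin{equation}
Q(a,b)\le1\quad\Longrightarrow\quad Q\big(a-s(b),\,b-s'(a)\big)<\tfrac14. \label{drop}
\end{equation}
Suppose this fails at $(a,b)$. Write $X=\xi^*(b)$, $Z=\zeta^*(a)$, $s=s(b)$, $s'=s'(a)$ and $a_1=a-s$. Since $Q(a_1,b-s')>0$, we have $s,s'<1$. Hence $\lambda>C_1$ and $X,Z\le\lambda^{1/N}$.

\emph{Step 1: choice of a scale.} Let $\eta=\beta/16$. The increments of $Q(a_1,\cdot)$ over the intervals $[b-2^{i+1}s',b-2^is']$, $i\ge0$, add up to at least $1/4$. For some $i$, with $S=2^is'$, we therefore have
\[
Q(a_1,b-S)-Q(a_1,b-2S)\ge m_0:=\tfrac14(1-2^{-\eta})2^{-\eta i}.
\]
In particular $S<b\le1$ and $2^i\le\lambda$. Define
\[
\varepsilon_1=\frac{m_0}{4X},\qquad m_1=\frac{c_0\varepsilon_1^4}{2},\qquad
\varepsilon_2=\frac{m_1}{8Z}=c_12^{-4\eta i}X^{-4}Z^{-1},
\]
where $c_1>0$ depends only on $c_0$ and $\beta$. Since $4\eta+5/N=\beta/2$, we have $\varepsilon_2\ge c_1\lambda^{-\beta/2}$. For large $C_1$ it follows that
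\[
\lambda^{-\beta}\le\varepsilon_2\le\varepsilon_1\le1,\qquad \lambda^{-\beta}\le c_0/4 .
\]

\emph{Step 2: a lower bound for $Q_b$.} For $0\le a'\le a_1$, let $D(a')=\int_{b-2S}^{b-S}\rho(a',b')\,db'$. Then $\int_0^{a_1}D\ge m_0$, and
\[
D(a')^2=2\int_{b-2S}^{b-S}\rho(a',b')\int_{b-2S}^{b'}\rho(a',b'')\,db''\,db'
\le2\int_{b-2S}^{b-S}(\rho\,Q_a)(a',b')\,db' .
\]
So \eqref{A} gives $\int_0^{a_1}D^2\le4\lambda^2SX$.

The set $J=\{b'\in[b-S,b]:\xi(b')\le2X\}$ has measure at least $S/2$. Fix $b'\in J$. Since $D\le Q_a(\cdot,b')$, inequality \eqref{B} shows that the points with $(a',b')\notin G_{\varepsilon_1}$ contribute at most $2X\varepsilon_1=m_0/2$ to $\int_0^{a_1}D$. Applying the Cauchy--Schwarz inequality on the remaining points, we find
\[
\int_0^{a_1}1_{G_{\varepsilon_1}}(a',b')\,da'\ge\frac{(m_0/2)^2}{4\lambda^2SX}=\frac{\varepsilon_1^2X}{\lambda^2S}.
\]
Now use \eqref{C}, together with $\lambda^{-5\beta}\le c_0\varepsilon_1^4/4$ and $S<1$. This yields
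\begin{equation}
Q_b(a_1,b')\ge\frac{c_0\varepsilon_1^4X}{S}-2X\lambda^{-5\beta}\ge\frac{m_1}{S},\qquad b'\in J. \label{spread}
\end{equation}

\emph{Step 3: a lower bound for $Q_a$.} The set $I=\{a'\in[a_1,a]:\zeta(a')\le2Z\}$ has measure at least $s/2$. Fix $a'\in I$. By monotonicity, \eqref{spread} holds with $a'$ in place of $a_1$. The exchanged form of \eqref{B} gives
\[
\frac{m_1}{S}\,\big|\{b'\in J:(a',b')\notin G_{\varepsilon_2}\}\big|\le2Z\varepsilon_2=\frac{m_1}4 .
\]
Thus $(a',b')\in G_{\varepsilon_2}$ for a set of $b'\in J$ of measure at least $S/4$. Since $2Z\le1/\varepsilon_2\le\lambda^\beta$, the exchanged form of \eqref{C} gives
\[
Q_a(a',b)+1\ge c_0\lambda^2\varepsilon_2^2S/4 .
\]
Integrate over $I$ and use $Q(a,b)\le1$. As $8\eta\le1$ and $N\ge8$, we obtain
\[
16\ge c_0\lambda^2\varepsilon_2^2Ss=c_0c_1^2C_1^2\,2^{(1-8\eta)i}X^{N-8}Z^{N-2}\ge c_0c_1^2C_1^2 .
\]
This is false for large $C_1$, which proves \eqref{drop}.

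\emph{Step 4: the area of the layer.} Since $\rho\ge0$,
\[
Q(a,b)-Q(a-s,b-s')\le[Q(a,b)-Q(a-s,b)]+[Q(a,b)-Q(a,b-s')].
\]
With $\bar Q=\min(Q,1)$, statement \eqref{drop} therefore implies that, everywhere on $\cS$,
\[
\tfrac14\,1_{\{1/2<Q\le1\}}\le[\bar Q(a,b)-\bar Q(a-s(b),b)]+[\bar Q(a,b)-\bar Q(a,b-s'(a))].
\]
The integral of the first bracket in $a$ is at most $s(b)$, and that of the second in $b$ is at most $s'(a)$. The Hardy--Littlewood maximal inequality in $L^N$ now gives \eqref{thin}.
\end{proof}

\subsection{Separation estimates for SW}

Let $g$ be a modulus with $\int_0^1ds/g(s)<\infty$. Its slope $L(s)=g(s)/s$ is nonincreasing and tends to infinity as $s\to0$. Given a level $q$ and a field \eqref{Y}, we write
\[
\lambda=L(\sqrt q),\qquad G_\varepsilon=\{z\in\cS:\varepsilon\sqrt q\le|Y(z)|\le\sqrt q/\varepsilon\}.
\]
In the next statement $r$ measures the size of a perturbation. The estimate is independent of $r$, so the effect of the perturbation persists as $r\to0$.

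\begin{proposition}[Separation estimate]\label{sep}
Let $K\ge1$ and $\beta\in(0,1]$, and let $q_*>0$ satisfy $L(\sqrt{q_*})\ge1$. Suppose that, for some $r>0$,
\begin{equation}
K^{-1}g(r)^2\le\rho\le K\,g(|Y|+r)^2\quad\text{on }\cS. \label{H1}
\end{equation}
Suppose also that for each $q\le q_*$ and each $b$ there is a variable $\Xi\ge0$, with $\|\Xi\|_p\le K_p$ for all $p<\infty$, such that almost surely
\begin{equation}
\int_0^a\rho\,da'\ge K^{-1}\int_0^ag(|Y|)^2\,1_{G_{\lambda^{-\beta}}}\,da'-q\lambda^{-5\beta}\,\Xi
\quad\text{whenever }Q(a,b)\le q. \label{H2}
\end{equation}
Assume the same with $a$ and $b$ exchanged. Then
\begin{equation}
P\big(Q(z_1)\le q\big)\le\frac{C}{h^2}\int_0^{\sqrt q}\frac{ds}{g(s)},\qquad r^2\le q\le q_*, \label{escape}
\end{equation}
where $C$ depends only on $K$, $\beta$ and the constants $K_p$.
\end{proposition}

\begin{proof}
Fix $q\in[r^2,q_*]$. We apply Lemma \ref{layer} to $\rho/q$ and $Q/q$, with $c_0=1/K$. Let $\xi(b)$ be the least element of $[1,\infty]$ for which \eqref{A}--\eqref{C} hold. It is jointly measurable in $b$ and the sample point.

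For fixed $b$, Lemma \ref{null} and (B1) give $Y(a,b)=\sqrt q\,B(Q(a,b)/q)$. Where $Q\le q$, \eqref{H1} and \eqref{scale} imply $\rho/q\le K\lambda^2(1+B^*)^2$, which controls \eqref{A}. The left side of \eqref{B} is at most the time in $[0,1]$ during which $|B|<\varepsilon$ or $|B|>1/\varepsilon$. This time is at most $\varepsilon(2l^*+B^*)$. Finally, $g(|Y|)^2\ge\varepsilon^2\lambda^2q$ on $G_\varepsilon$, so \eqref{H2} controls \eqref{C}. Therefore
\[
\xi(b)\le K(1+B^*)^2+2l^*+B^*+\Xi ,
\]
and $E\,\xi(b)^N\le C$ by (B3). The same holds for $\zeta$. Taking expectations in \eqref{thin} gives
\[
E\,\big|\{q/2<Q\le q\}\big|\le\frac{C}{L(\sqrt q)}\le C\int_{\sqrt{q/2}}^{\sqrt q}\frac{ds}{g(s)} .
\]
Sum this over the levels $2^{-k}q\ge r^2$. The part of $\{Q\le q\}$ not covered by these layers lies in $\{Q<r^2\}$. By \eqref{H1}, on that set $ab<K/L(r)^2$, so its area is at most $2\sqrt K/L(r)\le2\sqrt K\int_0^rds/g(s)$. We conclude that
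\[
E\,|\{Q\le q\}|\le C\int_0^{\sqrt q}\frac{ds}{g(s)} .
\]
If $Q(z_1)\le q$, then $\{Q\le q\}$ is the whole square, and \eqref{escape} follows.
\end{proof}

When the coefficient vanishes at the origin, this estimate produces a wave out of zero data.

\begin{proposition}[Spontaneous waves]\label{spont}
Let $\omega$ be a modulus with $\int_0^1dr/\omega(r)<\infty$. Take $\sigma(y)=\omega(|y|)$ and $u_0=u_1=0$. For each $z_0\in[0,T)\times\mathbb R$ there is a solution which vanishes outside the forward cone of $z_0$ and which, almost surely, does not vanish identically in any neighbourhood of $z_0$.
\end{proposition}

\begin{proof}
Let $\Gamma$ be the forward cone of $z_0$. For $r>0$ the function $\omega(|y|+r)$ is Lipschitz, so the equation
\[
u^r(z)=\frac12\int_{\Delta(z)\cap\Gamma}\omega(|u^r|+r)\,dW
\]
has a causal solution. On each square $\cS$ with lowest vertex $z_0$, the field $Y=u^r$ satisfies \eqref{H1} and \eqref{H2} with $g=\omega$, $K=8$, $\beta=1$ and $\Xi=0$.

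By Lemma \ref{approx}, $u^r$ converges in law, along a sequence $r\to0$, to a solution $u$ of the same equation with $r=0$. This field vanishes off $\Gamma$. Since $\sigma(0)=0$, it solves \eqref{mild}. The clocks at $z_1$ converge in law to $\frac18\int_\cS\omega(|u|)^2\,da\,db$, and \eqref{escape} shows that this variable is almost surely positive. Apply this to a sequence of squares with $h\to0$.
\end{proof}

\subsection{Loss of uniqueness for nondegenerate noise}

Proposition \ref{spont} relies on a zero of $\sigma$ and on special data. To dispense with both, we use coefficients which are rough at every point, as Barlow \cite{Ba} did for It\^o equations. Fix $0<\alpha<1$ and put $\Lambda=2^{1-\alpha}$. Choose scales such that
\begin{equation}
r_0=1,\qquad 0<r_{k+1}\le r_k/2,\qquad \sum_{k\ge0}\Lambda^{-k}\log(r_k/r_{k+1})<\infty, \label{scales}
\end{equation}
and define
\begin{equation}
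g(s)=\sum_{k\ge0}\Lambda^k\min(r_k,s),\qquad
\sigma(y)=1+\delta\sum_{k\ge0}\Lambda^kr_k\cos(y/r_k),\qquad 0<\delta<1/g(1). \label{rough}
\end{equation}
Then $g$ is a modulus, $\sigma$ has modulus $2\delta g$, and $\sigma$ lies between two positive constants. From now on $c$ and $C$ denote positive constants which may depend on $\sigma$, the data and $\cS$, but not on $r$, $q$ or the characteristic under consideration.

\begin{lemma}[Roughness of the coefficient]\label{coef}
For $r_{n+1}<s\le r_n$ we have $\Lambda^n\le L(s)\le C\Lambda^n$. In particular $\int_0^1ds/g(s)<\infty$. Moreover,
\begin{equation}
g(\theta s)\le C\theta^\alpha g(s),\qquad \theta,s\in(0,1], \label{power}
\end{equation}
and, if $0<|v|\le1$ and $I$ is an interval of length at least $C\,L(|v|)^{-1-\alpha}$, then
\begin{equation}
\frac1{|I|}\int_I\big(\sigma(y+v)-\sigma(y)\big)^2dy\ge c\,g(|v|)^2 . \label{mean}
\end{equation}
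\end{lemma}

\begin{proof}
For $r_{n+1}<s\le r_n$, the $n$th term of $g(s)$ is $\Lambda^ns$. The terms with $k\le n$ add up to at most $C\Lambda^ns$. The others add up to at most $\Lambda^{n+1}r_{n+1}\sum_{j\ge0}(\Lambda/2)^j\le C\Lambda^ns$. This gives the bounds on $L$, and \eqref{scales} gives the convergence of the integral.

If $r_{n+j+1}<\theta s\le r_{n+j}$, then $2^j\le2/\theta$. Hence $g(\theta s)\le C\Lambda^j\theta\,g(s)\le C\theta^\alpha g(s)$, which is \eqref{power}.

Now let $r_{n+1}<|v|\le r_n$ and $f(y)=\sigma(y+v)-\sigma(y)$. This is a uniformly convergent sum of sinusoids with frequencies $1/r_k$. The $n$th has amplitude
\[
2\delta\Lambda^nr_n\,|\sin(v/2r_n)|\ge\delta\Lambda^n|v|/2\ge c\,g(|v|).
\]
Fix a Schwartz function $\psi$ whose Fourier transform equals $1$ at $1$ and vanishes outside $(1/2,2)$. For any $y_0$, only the $n$th sinusoid contributes to $\int f(y_0+r_ns)\psi(s)\,ds$, so the absolute value of this integral is half that amplitude. Since $|f|\le2\delta g(|v|)$, there is a constant $R$ such that $\{|s|>R\}$ contributes at most half of this value. The Cauchy--Schwarz inequality on $[-R,R]$ proves \eqref{mean} for intervals of length $2Rr_n$. After halving $c$, it holds for all longer intervals. Finally, $r_n\le2^{-n}\le\Lambda^{-n(1+\alpha)}\le CL(|v|)^{-1-\alpha}$.
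\end{proof}

Take $\cS$ with $z_0$ at a positive time, and suppose that $u$ is a causal solution on $\Delta(z_1)$ for the coefficient \eqref{rough}. We test it by slightly resampling the noise, a device familiar from Tsirelson's work \cite{Ts}. Let $W''$ be an independent white noise. For small $r>0$ put $\vartheta=1-g(r)^2$, and define a white noise $W'$ by
\begin{equation}
W'=\vartheta W+\sqrt{1-\vartheta^2}\,W''\ \text{ on }\cS,\qquad W'=W\ \text{ elsewhere}. \label{resample}
\end{equation}
Write $u=\mathcal U(W)$ with $\mathcal U$ measurable, and let $u'=\mathcal U(W')$. This is a causal solution driven by $W'$. The backward cone of a point of $\Delta(z_1)\setminus\cS$ does not meet $\cS$, so $u'=u$ at such points. Hence $Y=u'-u$ has the form \eqref{Y}, with $\mathbf W=(W,W'')$ and $H=(\vartheta\sigma(u')-\sigma(u),\sqrt{1-\vartheta^2}\,\sigma(u'))$. Its density is given by
\begin{equation}
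8\rho=\big(\sigma(u+Y)-\sigma(u)\big)^2+2g(r)^2\sigma(u)\sigma(u'). \label{density}
\end{equation}
Thus \eqref{H1} holds with $K$ independent of $r$.

The first term in \eqref{density} may vanish where $Y\ne0$, so \eqref{H2} does not follow from a pointwise bound. It follows instead from the rapid motion of $u$ along the characteristics, which averages that term.

\begin{lemma}[Averaging along a characteristic]\label{average}
The field $Y=u'-u$ satisfies \eqref{H2} and its exchanged form, with $\beta=\alpha/7$ and with constants $K$, $K_p$, $q_*$ independent of $r$.
\end{lemma}

\begin{proof}
Fix $b$; the other direction is identical. By Lemma \ref{null} for the cone, $u(a,b)=w(a,b)+M(a)$, where $M$ is a martingale for the same filtration as $Y(\cdot,b)$. Its rate $d\langle M\rangle/da$ is $\frac18\int\sigma(u(a,b'))^2db'$, taken along the characteristic from the initial line to $(a,b)$. Since $\cS$ lies at positive times,
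\begin{equation}
c\le\frac{d\langle M\rangle}{da}\le C,\qquad |w_a|\le C\qquad\text{on }\cS. \label{rate}
\end{equation}
Put $\varepsilon=\lambda^{-\beta}$. Take $q_*$ so small that $\lambda\ge1$ and $2\sqrt q/\varepsilon\le2g(\sqrt q)\le1$ for $q\le q_*$.

\emph{Step 1: freezing the difference.} Let $\mu=\theta\varepsilon\sqrt q$, where $\theta\in(0,1/2]$ will be fixed below. Until then no constant depends on $\theta$. Set $\tau_0=0$, and let $\tau_{j+1}$ be the first $a>\tau_j$ at which $|Y(a,b)-v_j|=\mu$, where $v_j=Y(\tau_j,b)\in\mu\mathbb Z$. These stopping times divide $[0,h]$ into blocks. Let $\nu$ count the blocks which begin while $Q\le q$. By (B1) and (B4),
\begin{equation}
\|\nu\|_p\le C_p(\theta\varepsilon)^{-2}. \label{blocks}
\end{equation}
Call block $j$ \emph{active} if $\varepsilon\sqrt q/2\le|v_j|\le2\sqrt q/\varepsilon$. For an active block put
\[
\varphi_j(y)=\big(\sigma(y+v_j)-\sigma(y)\big)^2,\qquad \gamma_j=g(|v_j|).
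\]
For the other blocks put $\varphi_j=0$ and $\gamma_j=0$. Then $\varphi_j\le C\gamma_j^2$ and $\gamma_j\le\gamma:=2\lambda\sqrt q/\varepsilon$.

Every point of $G_\varepsilon$ on our line lies in an active block. On such a block $|Y-v_j|\le\mu\le2\theta|v_j|$, so \eqref{power} gives $|\sigma(u+Y)-\sigma(u+v_j)|\le C\theta^\alpha\gamma_j$. By \eqref{density} and \eqref{scale}, on every block we have
\begin{equation}
8\rho\ge\tfrac12\varphi_j(u)-C\theta^{2\alpha}\gamma_j^2,\qquad g(|Y|)^21_{G_\varepsilon}\le4\gamma_j^2 . \label{freeze}
\end{equation}

\emph{Step 2: a corrector.} On active blocks $L(|v_j|)\ge\varepsilon\lambda/2$. Thus \eqref{mean} applies to every $v_j$ of an active block with the common length $\ell=C(\varepsilon\lambda)^{-1-\alpha}$. Define
\[
\Phi_j=\varphi_j*k,\qquad k(y)=-\frac{(\ell/2-|y|)_+^2}{2\ell}.
\]
The distribution $k''$ is the unit mass at $0$ minus the uniform probability density on $[-\ell/2,\ell/2]$. Therefore $\Phi_j\in C^2$ and, with $c_2$ the constant on the right of \eqref{mean},
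\[
\varphi_j\ge c_2\gamma_j^2+\Phi_j'',\qquad |\Phi_j'|\le C\ell\gamma_j^2,\qquad |\Phi_j|\le C\ell^2\gamma_j^2 .
\]
In the following integrals $j$ is the index of the current block. Put
\[
A(a)=\int_0^a\gamma_j^2\,d\langle M\rangle,\qquad \mathcal N(a)=\int_0^a\Phi_j'(u)\,dM .
\]
The function $\Phi_j$ is selected at time $\tau_j$ from a finite deterministic family, so It\^o's formula applies to $\Phi_j(u)$ on block $j$. Each block contributes boundary terms of size at most $C\ell^2\gamma^2$. By \eqref{rate}, the drift $w_a$ contributes at most $C\ell A$ in total. Summing over the blocks gives, whenever $Q(a,b)\le q$,
\begin{equation}
\int_0^a\varphi_j(u)\,d\langle M\rangle\ge(c_2-C\ell)A(a)-2\mathcal N(a)-C\ell^2\gamma^2\nu . \label{ito}
\end{equation}
Since $\ell\to0$ as $q\to0$, we may decrease $q_*$ so that $C\ell\le c_2/4$ here.

\emph{Step 3: absorbing the martingale.} The drift $A$ controls the clock of $\mathcal N$, because $\langle\mathcal N\rangle\le C\ell^2\gamma^2A$. As in \cite{CrH}, write $\mathcal N=\tilde B(\langle\mathcal N\rangle)$ by (B1) and apply (B2). For all $a$ at once,
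\[
2\mathcal N(a)-\frac{c_2}4A(a)\le2\sup_{s\ge0}\Big(\tilde B(s)-\frac{c\,s}{\ell^2\gamma^2}\Big)=C\ell^2\gamma^2\,\mathcal E,
\]
where $\mathcal E$ is exponential with mean $1$. Combining this with \eqref{ito} and \eqref{freeze}, we obtain
\[
8\int_0^a\rho\,d\langle M\rangle\ge\Big(\frac{c_2}4-C\theta^{2\alpha}\Big)A(a)-C\ell^2\gamma^2(\nu+\mathcal E).
\]
Fix $\theta$ so that the first bracket is at least $c_2/8$. By \eqref{rate} and the second part of \eqref{freeze},
\[
\int_0^a\rho\,da'\ge c\int_0^ag(|Y|)^21_{G_\varepsilon}\,da'-C\ell^2\gamma^2(\nu+\mathcal E).
\]
Finally,
\[
\ell^2\gamma^2\varepsilon^{-2}\le Cq\lambda^{-2\alpha}\varepsilon^{-6-2\alpha}\le Cq\lambda^{-14\beta+8\beta}\le Cq\lambda^{-5\beta}.
\]
So \eqref{H2} holds with $\Xi=C\varepsilon^2(\nu+\mathcal E)$, whose moments are bounded by \eqref{blocks}.
\end{proof}

\begin{proposition}[Absence of causal solutions]\label{nocausal}
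For the coefficient \eqref{rough} and any data, SW has no causal solution on any backward cone of positive height.
\end{proposition}

\begin{proof}
Suppose there is one. Choose $\cS$ in the interior of the cone, and form $Y=u'-u$ as above. By Lemma \ref{average} and Proposition \ref{sep}, there is a fixed $q>0$ such that $P(Q(z_1)>q)\ge1/2$ for all small $r$. Hence
\begin{equation}
E\big(u'(z_1)-u(z_1)\big)^2=E\,Q(z_1)\ge q/2 . \label{sensitive}
\end{equation}
On the other hand, $E(F(W')-F(W))^2\to0$ as $r\to0$ for every square-integrable functional $F$ of the noise. For bounded continuous functions of finitely many Wiener integrals, this follows from \eqref{resample}. It extends to all $F$ by density, since $W'$ and $W$ have the same law. Taking $F(W)=u(z_1)$ contradicts \eqref{sensitive}.
\end{proof}

We can now give the complete answer.

\begin{theorem}[Uniqueness threshold for the Stochastic Wave equation]\label{main}
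Let $\omega$ be a modulus.
\begin{enumerate}
\item[(i)] If $\int_0^1dr/\omega(r)=\infty$, then for every $\sigma$ with modulus $\omega$ and all data, SW has a causal solution and pathwise uniqueness holds.
\item[(ii)] If $\int_0^1dr/\omega(r)<\infty$, then $\sigma(y)=\omega(|y|)$ has modulus $\omega$, and both uniqueness in law and pathwise uniqueness fail for zero data.
\item[(iii)] If $\int_0^1dr/\omega(r)<\infty$, then there is also a coefficient with modulus $\omega$ and $\frac12\le\sigma\le2$ such that, for all data and all $T>0$, solutions exist, none is causal, and pathwise uniqueness fails.
\end{enumerate}
In particular, for every $0<\alpha<1$, pathwise uniqueness fails for $\sigma(y)=|y|^\alpha$ with zero data. It fails with all data for the $\alpha$-H\"older Weierstrass coefficient
\[
\sigma(y)=1+\delta\sum_{k\ge0}2^{-\alpha k}\cos(2^ky),\qquad 0<\delta<1-2^{-\alpha}.
\]
\end{theorem}

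\begin{proof}
Part (i) is Lemma \ref{osgood}. Part (ii) follows from the subadditivity of $\omega$ and from Proposition \ref{spont}, since $u\equiv0$ is also a solution.

By Lemma \ref{approx} and Proposition \ref{nocausal}, for every coefficient \eqref{rough} solutions exist, none is causal, and pathwise uniqueness fails. The choice $r_k=2^{-k}$ gives the Weierstrass coefficient.

For (iii) it remains to fit \eqref{rough} under $\omega$. Take $\alpha=1/2$ and put
\[
s_k=\max\{s\in(0,1]:\omega(s)/s\ge\Lambda^k\omega(1)\},\qquad r_k=2^{-k}s_k .
\]
These are well defined because $\omega(s)/s$ is nonincreasing and unbounded near $0$. We have $r_0=1$ and $r_{k+1}\le r_k/2$. On $(s_{k+1},s_k]$ we have $\omega(s)<\Lambda^{k+1}\omega(1)s$, so
\[
\Lambda^{-k}\log\frac{r_k}{r_{k+1}}\le\Lambda^{-k}\log2+\Lambda\,\omega(1)\int_{s_{k+1}}^{s_k}\frac{ds}{\omega(s)} .
\]
Thus \eqref{scales} holds. If $r_{n+1}<s\le r_n$, then $s\le s_n$, and Lemma \ref{coef} gives $g(s)\le C\Lambda^ns\le C\omega(s)/\omega(1)$. The bound extends to $s>1$, where $g$ is constant. For small $\delta$, the coefficient \eqref{rough} therefore has modulus $\omega$ and lies between $\frac12$ and $2$.
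\end{proof}

\begin{remark}
If $\omega(r)=r\log^p(1/r)$ near $0$, the theorem places the threshold at $p=1$, with uniqueness at the endpoint. For the coefficients \eqref{rough}, it also shows that no subsequence of the approximations $u^n$ in Lemma \ref{approx} converges in probability, although their laws are tight.

Two questions are not settled here. The first is whether uniqueness in law survives for nondegenerate coefficients below the range of \cite{Han}. The second is whether a solution for \eqref{rough} can be adapted to the time filtration of $W$ by using noise from outside its backward cones.
\end{remark}

\end{document}
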